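# Spectral projectors and Hermitian diagonalization at the cost of one matrix multiplication

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $(H,S)$ be a Hermitian definite pencil of order $n$ whose $k$-th eigenvalue gap is $\gamma$, and let $b\approx\log(n\kappa(S)/(\epsilon\gamma))$. We compute the spectral projector of the $k$ smallest eigenvalues to error $\epsilon$, deterministically, within a constant factor of the bit cost of multiplying two $n\times n$ matrices of $b$-bit integers. In particular, $O(n^{\omega+\eta}b\log b)$ bit operations suffice. A converse reduction shows that a faster algorithm would give faster integer matrix multiplication. The main ingredient is a deterministic algorithm of the same cost for the full eigendecomposition of an arbitrary Hermitian matrix.

## 1. Introduction

Norms are spectral norms and logarithms are binary. As usual, $\omega$ is the exponent of matrix multiplication and $\eta>0$ is an arbitrary constant.

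**The projector problem.** We are given Hermitian $H,S\in\mathbb C^{n\times n}$ with $S\succ0$ and $\|H\|,\|S^{-1}\|\le1$, an index $1\le k<n$, and $\epsilon\in(0,1)$. Let $\lambda_1\le\dots\le\lambda_n$ be the eigenvalues of $S^{-1}H$, and assume $\gamma=\lambda_{k+1}-\lambda_k>0$. Let $\Pi_k$ be the spectral projector of $S^{-1}H$ for $\lambda_1,\dots,\lambda_k$. We must output $\tilde\Pi$ with $\|\tilde\Pi-\Pi_k\|\le\epsilon$. The $k$ largest eigenvalues are handled by negating $H$. Put

$$\kappa=\|S\|\|S^{-1}\|,\qquad b=\left\lceil\log\frac{4n\kappa}{\epsilon\gamma}\right\rceil .$$

**The diagonalization problem.** An *$\epsilon$-diagonalization* of a Hermitian $A$ is a pair $(\tilde U,\Lambda)$, with $\Lambda$ real diagonal, such that some exactly unitary $U$ satisfies

$$\|\tilde U-U\|\le\epsilon,\qquad \|A-U\Lambda U^*\|\le\epsilon .$$

For $\|A\|\le1$, the relevant parameter is $b=\Theta(\log(n/\epsilon))$.

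### 1.1 Previous results

Sobczyk, Mladenović and Luisier [SML, Theorem 1.1] gave the first end-to-end solution of the projector problem in nearly matrix multiplication time, building on Banks, Garza-Vargas, Kulkarni and Srivastava [BGKS]. The table lists these and later upper bounds in terms of $b$. Here $\omega_0>2$ is the exponent of a fixed multiplication algorithm.

| Source | Output | Arithmetic operations | Bits per number | Deterministic |
|---|---|---|---|---|
| [BGKS] | diagonalization | $O(n^{\omega+\eta}b^2)$ | $O(b^4\log n)$ | no |
| [SML] | projector | $O(n^{\omega+\eta}b^2)$ | $O(b^4\log n)$ | no |
| Shah [Sh] | diagonalization | $O(n^{\omega+\eta}b^2)$ | $O(b)$ | no |
| Demmel, Dumitriu, Schneider [DDS] | pencil diagonalization | $O(n^{\omega_0}b\log b)$ | exact arithmetic | no |
| Sobczyk [So] | diagonalization | $O(n^{\omega_0}\log n+n^2\operatorname{poly}b)$ | exact arithmetic | yes |

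Sobczyk [So] also proved that Schönhage's tridiagonal reduction is stable. He deduced a deterministic algorithm for the *eigenvalues* with bit cost $O(n^{\omega+\eta}b\log b+n^2\operatorname{poly}b)$. This derandomizes the gap computation of [SML], and hence its projector algorithm, but leaves the cost of the matrix sign iteration in place.

In related recent work, Zhu and Nie [ZN] separate the eigenvalues of tridiagonal matrices deterministically. Colbrook [Co] computes general Schur forms with logarithmic precision in randomized $\tilde O(n^3)$ time.

All of these finite-precision bounds for eigenvectors or projectors carry at least a factor $b^2$ in the leading term of the bit cost. I know of no earlier deterministic finite-precision algorithm for Hermitian diagonalization in nearly matrix multiplication time. Such an algorithm was asked for, for general matrices, in [BGKS, §6].

### 1.2 New results

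Call $F:\mathbb N^2\to[1,\infty)$ *regular* if, for some constant $\sigma>0$:

- $F(n,b)/n^{2+\sigma}$ is nondecreasing in $n$;
- $F(n,b)/b$ is nondecreasing in $b$;
- $F(2n,2b)=O(F(n,b))$.

Call $F$ a *multiplication bound* if $n\times n$ matrices of $b$-bit integers, with $b\ge\log n$, can be multiplied deterministically in $O(F(n,b))$ bit operations. By [DDHK] and [HH], $n^{\omega+\eta}b\log(2b)$ is a regular multiplication bound. Strassen's algorithm gives another, $n^{\log 7}b\log(2b)$.

**Theorem 1 (projectors).** The projector problem can be solved deterministically within each of the following bounds.

**(a)** $O(F(n,b))$ bit operations, for any regular multiplication bound $F$. In particular, $O(n^{\omega+\eta}b\log b)$ bit operations suffice. No estimate of $\gamma$ or $\kappa$ is needed.

**(b)** $O(n^{\omega+\eta}+n^2\log b)$ floating-point operations with $O(b)$ bits of precision, given an upper estimate of $b$ correct to a constant factor. Without the estimate, the operation count grows by a factor $O(\log\log(8/\gamma))$.

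**Theorem 2 (diagonalization).** Let $A$ be Hermitian of order $n$, and let $b\ge4$ be an integer with $n,\|A\|\le2^b$. A $2^{-b}$-diagonalization of $A$ can be computed deterministically within each of the following bounds.

**(a)** $O(F(n,b))$ bit operations, for any regular multiplication bound $F$.

**(b)** $O(n^{\omega+\eta}+n^2\log b)$ floating-point operations with $O(b)$ bits of precision.

**(c)** $O(n^{\omega_0}+n^{2+\eta}\log b)$ exact arithmetic operations, if matrices can be multiplied in $O(n^{\omega_0})$ operations with $\omega_0>2$.

**Theorem 3 (converse).** Let $F$ be regular. Suppose the projector problem can be solved deterministically in $O(F(n,b))$ bit operations, even just for real $H$, $S=I$ and $\gamma\ge1$. Then $F$ is a multiplication bound.

So the projector problem and integer matrix multiplication have exactly the same regular complexity bounds. Theorem 2 makes no assumption on the spectrum. Its parts (a) and (c) also remove the factor $\log n$ in the leading term of [So], which matters once a multiplication algorithm is fixed.

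The optimality in Theorem 3 concerns the worst case for given $n$ and $b$. Constants are not optimized. In particular, we do not match Shah's coefficient $1$ in front of $\log(1/\epsilon)$ in the precision.

### 1.3 Method

An *arrow of width $r$* is a Hermitian matrix

$$A=\begin{pmatrix}A_0&B^*\\B&D\end{pmatrix},\qquad A_0\in\mathbb C^{r\times r},\quad D\text{ diagonal}.\tag{1}$$

Every Hermitian matrix of order $n$ is an arrow of width $n$. Band reduction [Ru, Sc] followed by divide and conquer [Cu, GE, Ar] reduces an arrow to narrower arrows. Accumulating the full unitary factor would cost a full matrix product at each halving of the bandwidth.

We instead track only $r+1$ rows: the first $r$ rows of the eigenvector matrix, and the sum of the others. If the entries of $D$ are slightly separated, the classical Cauchy-like formula for the eigenvectors recovers all but at most one entry of each column. The column sum recovers the last entry. This raises the precision by a constant factor while the width drops by as large a constant factor as we like, so the costs form a geometric series.

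At width one we use a secular equation solver with a worst-case guarantee. It reaches the region of quadratic convergence after $O(\log n)$ evaluations, independently of $b$.

## 2. Conventions

**Arithmetic.** Bit operations are steps of a multitape Turing machine with random-access memory, where moving an $\ell$-bit word to or from an $a$-bit address costs $\ell+a$. Input entries can be read to any number of binary places at linear cost. We always have $b\ge\log n$, so copying and index arithmetic are absorbed in our bounds.

We compute with complex fixed-point numbers. Matrix products are computed exactly and then rounded. A computed approximation to a Hermitian matrix is replaced by its Hermitian part, which does not increase the error. Division and square roots cost a constant times integer multiplication [BZ].

We analyze bit operations and arithmetic operations together. Arithmetic operations are $+,-,\times,/,\sqrt{\ }$, comparisons and roundings. Define

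$$\mu(r,b)=\begin{cases}F(r,b)/r^2&\text{for bit operations},\\ r^{\omega_0-2}&\text{for arithmetic operations (then }\sigma=\omega_0-2).\end{cases}$$

Changing either argument by a constant factor changes $\mu$ by at most a constant factor, and

$$\mu(r,b)\le(r/s)^\sigma\mu(s,b)\qquad(r\le s).\tag{2}$$

A scalar operation on $O(b)$-bit numbers costs $O(\mu(1,b))$. By cutting into square blocks, a $p\times q$ by $q\times t$ product costs

$$O\big(pqt\,\mu(w,b)/w\big),\qquad w=\min(p,q,t).\tag{3}$$

A round-to-nearest floating-point machine with a sufficiently long $O(b)$-bit significand simulates each scalar fixed-point operation in $O(1)$ operations. Rounding to a grid is done by adding and subtracting a large constant. For every $\omega_0>\omega$, the algorithm of [DDHK] multiplies $r\times r$ matrices $X,Y$ in $O(r^{\omega_0})$ floating-point operations with error $r^{O(1)}\mathbf u\|X\|\|Y\|$, where $\mathbf u$ is the unit roundoff. With $O(b)$ bits, rounding its output gives the exact fixed-point product. Hence our counts of operations on $O(b)$-bit numbers hold in floating point.

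**Parameters.** A routine *with parameter $b\ge4$* uses $N=2^b$. It accepts matrices of order $n\le N$ and norm at most $N$, and must achieve error $1/N$. It first rounds its input to multiples of $N^{-c}$, for a suitable constant $c$. Outside calls to the solvers defined below, it works with $O(b)$-bit numbers.

We write $n_0\ge2$ for the order of the original matrix. Every call has $N\ge n_0$.

**Reductions.** Let $A$ be Hermitian of order $n$, and let $Z$ have $n$ columns. A *$\delta$-reduction* of $(A,Z)$ is a pair $(A',Z')$, with $A'$ Hermitian, for which an exactly unitary *witness* $Q$ satisfies

$$\|A'-Q^*AQ\|\le\delta,\qquad\|Z'-ZQ\|\le\delta .$$

By unitary invariance, a $\delta_1$-reduction followed by a $\delta_2$-reduction is a $(\delta_1+\delta_2)$-reduction. The errors in every chain below sum to less than $1$, so by induction all intermediate norms stay below $2N$.

A matrix has *bandwidth $h$* if its entries vanish for $|i-j|>h$.

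**Solvers.** A *width-$r$ solver* takes an arrow of width at most $r$, with parameter $b$, and returns a $1/N$-diagonalization. It has *rate* $a(b)$ if it costs at most $n^2a(b)$ on arrows of every order $n\le n_0$.

## 3. Unitary reductions

This section adapts classical algorithms so that they update only a few rows $Z$. The first lemma is essentially known [Sc, DDH]. We prove it in our cost model.

**Lemma 4 (QR).** Let $X$ have at most $m\le N$ rows and columns, with $\|X\|\le N$. At cost $O(m^2\mu(m,b))$ one can compute $\tilde Q$ and an upper triangular $R$ such that some unitary $Q$ satisfies $\|\tilde Q-Q\|\le1/N$ and $\|Q^*X-R\|\le1/N$.

*Proof.* We may assume that $X$ is square. If it is tall, append zero columns. If it is wide, treat its leading square part and multiply the rest by $\tilde Q^*$. Round $m$ up to a power of two.

First consider annihilating a block $B$ stacked below a square upper triangular block $T$, with all dimensions at most $m$. Split both into $2\times2$ blocks of dimensions at most $m/2$, allowing empty blocks. Recursively annihilate $B_{11}$ and $B_{21}$ against $T_{11}$, and then $B_{12}$ and $B_{22}$ against $T_{22}$. After each call, apply the returned factor to the remaining columns and accumulate it. For $m=1$, use a Givens rotation, or the identity if both entries vanish. The cost satisfies $t(m)\le4t(m/2)+O(m^2\mu(m,b))$, so it is $O(m^2\mu(m,b))$ by (2).

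To triangularize $X$, recursively triangularize $X_{11}$, annihilate $X_{21}$ against it, and recursively triangularize the updated $X_{22}$. The same cost bound holds.

Store all entries as multiples of $u$. Let $e(m)$ be such that both procedures guarantee

$$\|\tilde Q-Q\|\le e(m),\qquad\|Q^*X-R\|\le e(m)\max(1,\|X\|).$$

A nonzero stored vector has norm at least $u$. Its Givens rotation can therefore be computed within $O(u)$ using $O(\log(N/u))$ bits, and $e(1)=O(u)$.

Each of the at most four stages replaces the current matrix $X'$ by $Q_i^*X'+E$, where $Q_i$ is unitary and

$$\|E\|\le\big(2e(m/2)+O(mu)\big)\max(1,\|X'\|).$$

Take $Q$ to be the product of the $Q_i$. As long as $e(m/2)+mu\le1$, we obtain $e(m)=O(e(m/2)+mu)$. Thus $e(m)\le(2m)^{O(1)}u$, and $u=N^{-c}$ suffices. ∎

**Lemma 5 (halving the bandwidth).** Let $A$ have bandwidth $2h$, and let $Z$ have at most $s$ rows, where $h\le n$ and $h\le s\le2n$. At cost $O(n^2\mu(s,b))$ one can compute a $1/N$-reduction in which $A'$ has bandwidth $h$ and the witness has the form $I_h\oplus Q'$.

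*Proof.* Partition the indices into $m=\lceil n/h\rceil$ blocks of size $h$, the last possibly smaller. Then $A$ is block pentadiagonal. We chase bulges as in [Ru, Sc], in sweeps $j=1,\dots,m-2$. Before sweep $j$, the matrix is block pentadiagonal and its first $j-1$ block columns are tridiagonal.

The first step of sweep $j$ is a unitary similarity on blocks $\{j+1,j+2\}$ that annihilates block $(j+2,j)$ against $(j+1,j)$. These two block rows vanish to the left of column $j$, so earlier columns are unaffected.

A step on $\{i,i+1\}$ mixes two block rows that vanish to the right of column $i+3$. It therefore creates at most one block outside the band, at $(i+3,i)$, together with its adjoint. The next step acts on $\{i+2,i+3\}$ and annihilates this block against $(i+2,i)$. These two rows vanish to the left of column $i\ge j+1$, so nothing is created on the left. The sweep ends when $i+3>m$, and the invariant then holds for $j+1$.

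After all sweeps, $A$ is block tridiagonal. In a final sweep, for $i=1,\dots,m-1$, make block $(i+1,i)$ upper triangular by a similarity on block $i+1$. The bandwidth is now $h$, and no step has acted on block $1$.

Each of the $O(m^2)$ steps uses Lemma 4 and $O(1)$ products of order $O(h)$. Together they cost $O(n^2\mu(h,b))$.

It remains to update $Z$. The steps of one sweep act on disjoint blocks, so their product is block diagonal, with bandwidth $2h$. Multiply these $O(n/h)$ matrices in consecutive pairs, in rounds, until the bandwidth bound first reaches $s$. A round with bandwidth bound $w$ has $O(n/w)$ products, each of cost $O(nw\,\mu(w,b))$. By (2), all rounds together cost $O(n^2\mu(s,b))$. There remain $O(n/s)$ factors of bandwidth $O(s)$. Applying each to $Z$ costs $O(ns\,\mu(s,b))$.

Run Lemma 4, and round every product, to accuracy $\delta=N^{-c}$. Store annihilated blocks as exact zeros. Each of the $O(n^2)$ steps then differs by $O(N\delta)$ from the similarity by the exact unitary of Lemma 4. Let $Q$ be the product of these unitaries. The matrix $Z'$ is $Z$ times $O(n^2)$ factors, each within $\delta$ of the corresponding unitary, evaluated with $O(n)$ rounded products. Both total errors are $O(N^3\delta)$, which is at most $1/N$ for large $c$. ∎

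The next lemma is a fast-multiplication analogue of known $O(n^2r)$ reductions for diagonal-plus-low-rank matrices, such as [GR].

**Lemma 6 (arrow to band).** Let $A$ be an arrow of width $r\le n$, and let $Z$ have at most $2r$ rows. At cost $O(n^2\mu(r,b))$ one can compute a $1/N$-reduction in which $A'$ has bandwidth $r$.

*Proof.* Write $[r]=\{1,\dots,r\}$. For an interval $I$ of indices beyond $r$, we give a procedure that brings the principal submatrix on $[r]\cup I$ to bandwidth $r$, with a witness acting only on $I$. We apply it to $I=\{r+1,\dots,n\}$.

If $|I|\le r$, the submatrix has bandwidth $2r$. Apply Lemma 5 with $h=r$ and $s=2r$.

Otherwise split $I$ into halves $I_1,I_2$ with $|I_1|-|I_2|\in\{0,1\}$, and treat each recursively. The block between $I_1$ and $I_2$ remains zero. Interleave the halves: within the submatrix, the $t$-th index of $I_1$ goes to position $r+2t-1$, and the $t$-th index of $I_2$ goes to $r+2t$.

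Distances within each half double. If $i\le r$ is coupled to the $t$-th index of a half, then $t\le i$, so their new distance is at most $r+2t-i\le2r$. The submatrix thus has bandwidth $2r$, and Lemma 5 again applies.

While $I$ is being processed, it is coupled to no index outside $[r]\cup I$. Hence each call to Lemma 5, made with parameter $3b$ and the corresponding columns of $Z$, is an $N^{-3}$-reduction of the whole pair. There are at most $2n$ calls, so the total error is at most $1/N$.

At depth $j$ there are at most $2^j$ calls, each of order $O(n/2^j)$. The costs sum to $O(n^2\mu(r,b))$. ∎

**Lemma 7 (band to diagonal).** Suppose a width-$h$ solver of rate $a$ is available. Let $A$ have bandwidth $h\ge1$, and let $Z$ have at most $s$ rows, where $h\le s\le2n$. A $1/N$-reduction with diagonal $A'$ can be computed at cost

$$O(n^2\mu(s,b))+2n^2a(4b).$$

*Proof.* Build a binary tree of intervals with root $\{1,\dots,n\}$. An interval of length at most $h$ is a leaf. Otherwise remove its $h$ middle indices, the *separator*, and take the nonempty remaining pieces as its children. There are at most $n$ nodes. At depth $j$ there are at most $2^j$ nodes, each of length at most $n/2^j$. Hence $\sum_I|I|^2\le2n^2$.

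Process children before parents. At node $I$, diagonalize the current block $A[I,I]$, obtaining $(\tilde U,\Lambda)$. Replace this block by $\Lambda$. Multiply $A[I^c,I]$ and the columns of $Z$ indexed by $I$ on the right by $\tilde U$, and update $A[I,I^c]$ symmetrically.

We claim that when $I$ is processed, it is coupled to no index at distance more than $h$ from $I$. This holds initially. Every earlier step acts either inside $I$ or on a node disjoint from $I$. Such a node is cut off from $I$ by the separator of their lowest common ancestor, so it lies entirely at distance more than $h$. Both kinds of step preserve the zero block, which proves the claim.

It follows that $A[I^c,I]$ has at most $2h$ nonzero rows. Also, the children of $I$ are diagonal and are not coupled to each other. Thus $A[I,I]$ is, up to a permutation, an arrow of width at most $h$. This is also true at a leaf.

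Call the solver with parameter $4b$, and round the products to accuracy $N^{-4}$. Each step is then a reduction with error at most $(2N+2)N^{-4}\le3N^{-3}$. The total error, including the initial rounding, is at most $1/N$.

The solver calls cost at most $2n^2a(4b)$. Put $m_j=\lfloor n/2^j\rfloor$. By (3), the products at depth $j$ cost $O(nm_j\,\mu(s,b))$ if $m_j\ge s$, and $O(ns\,\mu(m_j,b))$ otherwise. By (2), both series sum to $O(n^2\mu(s,b))$. ∎

## 4. Reducing the width

**Proposition 8.** Let $h<r$ be powers of two. From a width-$h$ solver of rate $a$, one obtains a width-$r$ solver of rate

$$a'(b)=c\log(r/h)\,\mu(r,b)+2a(36b),\tag{4}$$

where $c$ does not depend on $r,h,b,n_0$ or the given solver.

*Proof.* Let $A$ be an arrow (1) of order $n$ and width $\rho\le\min(r,n)$. If $\rho\le h$, call the given solver with parameter $36b$. Assume now that $\rho>h$, and put

$$\tau=N^{-3},\qquad\delta=N^{-8}.$$

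*Step 1: separate the diagonal.* Round $A$ to multiples of $N^{-4}$. Sort the entries of $D$, and add $i\tau$ to the $i$-th smallest. This changes $A$ by at most $2N^{-2}$. From now on $A$ denotes the modified matrix. Its norm is at most $2N$, and the entries $d_i$ of $D$ differ pairwise by at least $\tau$.

*Step 2: compute $\rho+1$ rows.* Let $\mathbf 1$ be the all-ones vector of length $n-\rho$, and set

$$Z=\begin{pmatrix}I_\rho&0\\0&\mathbf 1^{T}\end{pmatrix}.$$

Apply Lemma 6 to $(A,Z)$. Apply Lemma 5 repeatedly, replacing the bandwidth $w$ by $\lceil w/2\rceil$, until it is at most $h$. Then apply Lemma 7. Use $s=2\rho$ and parameter $9b$ throughout.

There are $\lceil\log(\rho/h)\rceil\le\log(r/h)$ halvings, and at most $N$ reductions in all. Their composition is a $\delta$-reduction $(\Lambda,Z')$ with $\Lambda=\operatorname{diag}(\theta_1,\dots,\theta_n)$. Write its witness and its computed rows as

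$$U=\begin{pmatrix}Y\\X\end{pmatrix},\qquad Z'=\begin{pmatrix}\tilde Y\\\zeta\end{pmatrix},$$

where $Y$ and $\tilde Y$ have $\rho$ rows. Then

$$\|AU-U\Lambda\|\le\delta,\qquad\|\tilde Y-Y\|\le\delta,\qquad\|\zeta-\mathbf 1^TX\|\le\delta.\tag{5}$$

*Step 3: recover $X$.* The lower block of the first inequality in (5) reads $\|BY+DX-X\Lambda\|\le\delta$. Since $\|B\|\le2N$,

$$\big|(\theta_j-d_i)X_{ij}-(B\tilde Y)_{ij}\big|\le(2N+1)\delta.\tag{6}$$

Call $(i,j)$ *exceptional* if $|\theta_j-d_i|<\tau/2$. By Step 1, each column has at most one exceptional position. At the other positions, compute

$$\tilde X_{ij}=\frac{(B\tilde Y)_{ij}}{\theta_j-d_i}.$$

By (6), the error is at most $5N\delta/\tau=5N^{-4}$, including rounding. At an exceptional position, set

$$\tilde X_{ij}=\zeta_j-\sum_{i'\ne i}\tilde X_{i'j}.$$

By (5), the error is at most $\delta+5(n-1)N^{-4}\le5N^{-3}$.

Let $\tilde U$ be $\tilde Y$ stacked on $\tilde X$. Every entry of $\tilde U-U$ has modulus at most $5N^{-3}$, so $\|\tilde U-U\|\le5N^{-2}\le1/N$. The original matrix is within $2N^{-2}+\delta\le1/N$ of $U\Lambda U^*$. Thus $(\tilde U,\Lambda)$ is a $1/N$-diagonalization.

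Steps 1 and 3 need the product $B\tilde Y$ and $O(n^2)$ scalar operations. By (3), they cost $O(n^2\mu(r,b))$. Step 2 costs $O(n^2\log(r/h)\,\mu(r,b))+2n^2a(36b)$. ∎

The proof does not require the eigenvalues $\theta_j$ to be separated. Step 3 approximates the particular unitary $U$ selected by Step 2, so repeated eigenvalues cause no loss of orthogonality.

## 5. Width one

**Proposition 9.** There is a width-$1$ solver that uses $O(b)$-bit numbers. Its rate is $O(\mu(1,b)\log n_0)$ in bit operations, and $O(\log n_0+\log b)$ in arithmetic operations.

*Proof.* Order one is trivial. Otherwise write

$$A=\begin{pmatrix}\alpha&z^*\\z&D\end{pmatrix}.$$

Perform Step 1 of Proposition 8, with $\tau=N^{-3}$. Then replace each $z_j$ with $|z_j|<\tau$ by $\tau$. The total change is at most $3N^{-2}$. We approximate an exact eigendecomposition of the modified matrix.

Put $w_j=|z_j|^2\ge N^{-6}$. The eigenvalues are the roots of the secular function

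$$f(x)=x-\alpha+\sum_j\frac{w_j}{d_j-x}.$$

We have $f'\ge1$, and there is exactly one root in each of the $n$ open intervals determined by the poles $d_j$. An eigenvector for the root $\lambda$ is $v(\lambda)=\big(1,(z_j/(\lambda-d_j))_j\big)$.

Let $d_i$ be a pole nearest to $\lambda$. All other poles are at distance at least $\tau/2$ from $\lambda$. Since $f(\lambda)=0$ and $\|A\|\le2N$,

$$\frac{w_i}{|\lambda-d_i|}\le4N+\frac{8N^2}{\tau}\le N^6,\qquad\text{so}\qquad|\lambda-d_i|\ge N^{-12}.\tag{7}$$

If $|\tilde\lambda-\lambda|\le N^{-30}$, then (7) gives $\|v(\tilde\lambda)-v(\lambda)\|\le4N^{-5}$. As $\|v(\lambda)\|\ge1$, normalization at most doubles this error. The exact normalized eigenvectors form a unitary matrix. Roots accurate to $N^{-30}$ therefore give a $1/N$-diagonalization in $O(n^2)$ further operations.

It remains to find one root to this accuracy at cost $n$ times the claimed rate.

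*Comparisons.* Let $x$ lie in the root's interval, with $|x|\le N^{O(1)}$ and distance at least $N^{-13}$ from the poles. Evaluate $f(x)$ within $N^{-31}$, using $O(n)$ operations on $O(b)$-bit numbers. If the result has modulus at most $N^{-31}$, then $f'\ge1$ shows that $x$ is accurate enough, and we stop. Otherwise the computed sign is correct. We may thus assume that we can compare the root with any such $x$.

*Step 1: move to the nearest pole.* At most one comparison, at the midpoint of the interval, identifies the nearest pole. Translate it to $0$. If necessary, replace $f(x)$ by $-f(-x)$, which has the same form. We keep the same notation.

The root is now $\xi\in[N^{-12},4N]$. Let $\Delta\in(0,\infty]$ be the least positive pole, so that $\xi\le\Delta/2$. Any later comparison with a point $x\ge\Delta/2$ has a known answer. A point $0<x<\Delta/2$ is at distance $x$ from the poles, and all the points used below are at least $N^{-13}$.

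*Step 2: find $\xi$ within a constant factor.* The set $J=\{j:|d_j|<2\xi\}$ includes the pole at $0$ and no positive pole. Determine it by binary search among the negative poles, using $O(\log n)$ comparisons. Write

$$f(x)=\beta+x\phi(x)-\frac{\psi(x)}x,$$

where

$$\beta=-\alpha+\sum_{j\notin J}\frac{w_j}{d_j},\qquad
\phi(x)=1+\sum_{j\notin J}\frac{w_j/d_j^2}{1-x/d_j},\qquad
\psi(x)=\sum_{j\in J}\frac{w_j}{1-d_j/x}.$$

Among these three sums, only $\beta$ can involve cancellation near the root. A similar isolation of one coefficient is used in [JSB]. Put

$$\phi_0=1+\sum_{j\notin J}\frac{w_j}{d_j^2},\qquad\psi_0=\sum_{j\in J}w_j>0.$$

For $j\notin J$ we have $|\xi/d_j|\le1/2$. For $j\in J$ we have $0\le-d_j/\xi\le2$. Hence $\phi(\xi)/\phi_0$ and $\psi(\xi)/\psi_0$ both lie in $[1/3,3]$. The function $q(x)=\beta+\phi_0x-\psi_0/x$, which increases on $x>0$, therefore satisfies

$$q(\xi/3)\le f(\xi)=0\le q(3\xi).$$

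So its positive root $\big(-\beta+\sqrt{\beta^2+4\phi_0\psi_0}\big)/(2\phi_0)$ lies in $[\xi/3,3\xi]$.

All quantities here are at most $N^{O(1)}$ in modulus, and $\phi_0\ge1$. Thus $O(b)$ bits suffice to compute this root within $N^{-14}$. The result $x_0$ satisfies $\xi\in[x_0/4,4x_0]$. A constant number of bisection steps now gives $x_1$ with $|x_1-\xi|\le x_1/100$.

*Step 3: rescale and apply Newton's method.* Define

$$g(y)=\frac{f(x_1+x_1y)}{x_1f'(x_1)}=g(0)+\sum_{j=0}^{n-1}\frac{p_j\,y}{1-t_jy}.$$

Here $p_0=1/f'(x_1)$ and $t_0=0$, and for $j\ge1$,

$$p_j=\frac{w_j}{(d_j-x_1)^2f'(x_1)},\qquad t_j=\frac{x_1}{d_j-x_1}.$$

The $p_j$ are nonnegative and sum to $1$. Every pole is at distance at least $\xi$ from $\xi$, hence at least $0.98x_1$ from $x_1$. So $|t_j|\le2$. It follows that

$$0.9\le g'(y)\le1.1,\qquad|g''(y)|\le5\qquad\text{for }|y|\le1/50 .$$

The root $y^*=\xi/x_1-1$ satisfies $|y^*|\le1/100$, so $|g(0)|\le1$. Compute $g(0)$ and all $p_j,t_j$ once, to $O(b)$ bits.

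Start from $y_0=0$, and put $e_\ell=\frac14\,25^{-2^\ell}$, so that $e_0=1/100$. If $|y_\ell-y^*|\le e_\ell$, an exact Newton step leaves error at most $\frac5{1.8}e_\ell^2\le3e_\ell^2$. Computing the step within $e_\ell^2$ gives $|y_{\ell+1}-y^*|\le4e_\ell^2=e_{\ell+1}$. After $\log b+O(1)$ steps we have $e_\ell\le N^{-32}$, and $x_1(1+y_\ell)$ is accurate enough.

*Cost.* One root takes $O(n(\log n+\log b))$ arithmetic operations.

For the bit cost, observe that the coefficients of $g$ are bounded by $2$ and all denominators are at least $0.9$. Newton step $\ell$ can therefore be performed with everything truncated to $O(2^\ell+\log n_0)$ bits. The truncated copies of a coefficient are prepared by successively halving its length, at total cost $O(b)$.

Since $F(1,p)/p$ is nondecreasing, the steps with $2^\ell\ge\log n_0$ cost $O(n\mu(1,b))$ in total. The earlier Newton steps and the preparation use $O(n\log n_0)$ operations on $O(b)$-bit numbers. One root thus costs $O(n\mu(1,b)\log n_0)$ bit operations. ∎

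## 6. Proof of Theorem 2

Assume $n=n_0\ge2$, and regard $A$ as an arrow of width $n$.

**(a)** Choose a constant $C\ge1$ with $\mu(r,36b)\le C\mu(r,b)$ for all $r,b$. Choose a constant power of two $K$ with $K^{\sigma/2}\ge2C$. Let $r=K^L$ be the least power of $K$ that is at least $n$.

Start from Proposition 9, and apply Proposition 8 along the widths $1,K,\dots,K^L$. Unrolling (4), the final rate is at most

$$c\log K\sum_{\ell=0}^{L-1}2^\ell\mu(r/K^\ell,36^\ell b)+O\big(2^L\mu(1,36^Lb)\log n\big).$$

By (2), for $0\le\ell\le L$,

$$2^\ell\mu(r/K^\ell,36^\ell b)\le(2C)^\ell K^{-\sigma\ell}\mu(r,b)\le K^{-\sigma\ell/2}\mu(r,b).$$

The rate is therefore $O\big((1+r^{-\sigma/2}\log n)\,\mu(r,b)\big)$. Since $n\le r<Kn$, this is $O(\mu(n,b))$, and the cost is $O(F(n,b))$. The deeper levels use numbers longer than $O(b)$ bits, and this bound includes their full cost.

**(b)** Apply Proposition 8 only once, with $h=1$ and $r$ the least power of two that is at least $n$. All numbers then have $O(b)$ bits. The operation count is $O(n^{\omega_0}\log n+n^2\log b)$. Take $\omega_0=\omega+\eta/2$.

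**(c)** Use the recursion of (a) with $\mu(r,b)=r^{\omega_0-2}$, choosing $K$ so that $K^{\min(\sigma,\eta)/2}\ge2$. Roundings may be omitted, since all error bounds remain valid without them. The sum over the levels is $O(n^{\omega_0-2})$, as before. Width one contributes

$$O\big(2^L(\log n+\log b)\big)=O\big(n^{\omega_0-2}+n^\eta\log b\big)$$

to the rate. Multiplying by $n^2$ proves the claim. ∎

## 7. Proof of Theorem 1

We may take $\epsilon$ to be a power of two. Put $W=S^{-1/2}$ and $A=WHW$. Then $\|W\|,\|A\|\le1$, and $A$ has eigenvalues $\lambda_1,\dots,\lambda_n$. Let $P$ be its orthogonal spectral projector for $\lambda_1,\dots,\lambda_k$. Since $S^{-1}H=WAW^{-1}$,

$$\Pi_k=WPWS.$$

From the diagonal of $S$, compute a power of two $\nu$ with $\operatorname{tr}S\le\nu\le4\operatorname{tr}S$. We have $\gamma\le2\|A\|\le2\|S^{-1}\|$, and hence $\|S\|\le2\kappa/\gamma$. Thus

$$\gamma\le2,\qquad1\le\|S\|\le\nu\le8n\kappa/\gamma.\tag{8}$$

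**One trial.** Let $p\ge p_0:=\lceil\log(16n\nu/\epsilon)\rceil$ and $\delta=2^{-p}$. Evaluate each matrix expression below within $\delta$, using $O(p)$ bits.

1. Compute a $\delta$-diagonalization $(\tilde V,\Sigma)$ of $S$. Form $\tilde W=\tilde V\Sigma^{-1/2}\tilde V^*$.
2. Form $\tilde A=\tilde WH\tilde W$, and compute a $\delta$-diagonalization $(\tilde U,\Lambda)$ of it. Order the columns so that the entries $\tilde\lambda_i$ of $\Lambda$ increase.
3. Let $\tilde U_k$ be the first $k$ columns of $\tilde U$. Form $\tilde\Pi=\tilde W\tilde U_k\tilde U_k^*\tilde WS$ and $\tilde\gamma=\tilde\lambda_{k+1}-\tilde\lambda_k$.

By Theorem 2, a trial costs $O(F(n,p))$ bit operations. Alternatively, it costs $O(n^{\omega+\eta}+n^2\log p)$ floating-point operations with $O(p)$ bits.

**Error of a trial.** For $X,Y\succeq aI$ with $a>0$, the formula $X^{-1/2}=\frac2\pi\int_0^\infty(X+t^2I)^{-1}dt$ and the resolvent identity give

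$$\|X^{-1/2}-Y^{-1/2}\|\le\tfrac12a^{-3/2}\|X-Y\|.$$

Let $V$ and $U$ be the exact unitaries of the two diagonalizations. Apply this inequality to $S$ and $V\Sigma V^*$, with $a=1-\delta$. It yields $\|\tilde W-W\|=O(\delta)$. Consequently, for an absolute constant $c_1$,

$$\|A-U\Lambda U^*\|\le c_1\delta,\qquad|\tilde\gamma-\gamma|\le2c_1\delta,\tag{9}$$

where the second bound follows from Weyl's inequality.

Suppose $\gamma\ge2c_1\delta$. Then $\tilde\lambda_1,\dots,\tilde\lambda_k$ lie at least $\gamma-c_1\delta\ge\gamma/2$ below $\lambda_{k+1}$. The Davis–Kahan $\sin\Theta$ theorem [DK] bounds the distance between the two rank-$k$ projectors by the norm of the perturbation divided by this separation:

$$\|U_kU_k^*-P\|\le2c_1\delta/\gamma.$$

Together with (8), this gives an absolute constant $c_2$ such that

$$\|\tilde\Pi-\Pi_k\|\le c_2\delta\nu/\gamma.\tag{10}$$

**Stopping rule.** Accept the trial if

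$$\tilde\gamma\ge(4c_1+c_2)\,\delta\nu/\epsilon .$$

If the trial is accepted, then (9) and $\nu/\epsilon\ge1$ give $\gamma\ge(2c_1+c_2)\delta\nu/\epsilon$. So (10) applies, and the error is at most $\epsilon$.

Conversely, (9) shows that the trial is accepted whenever $\gamma\ge(6c_1+c_2)\delta\nu/\epsilon$. This holds once $p\ge p_0+\log(2/\gamma)+O(1)$. By (8), this threshold is $O(b)$.

Run trials with $p=p_0,2p_0,4p_0,\dots$ until one is accepted. There are $O(\log\log(8/\gamma))$ trials, and the last has $p=O(b)$. Since $F(n,p)/p$ is nondecreasing, the total bit cost is $O(F(n,b))$. If an upper estimate of $b$ is given, one trial suffices. This proves (a) and (b). ∎

## 8. Proof of Theorem 3

Let $X,Y$ be $m\times m$ integer matrices with entries below $2^b$ in modulus, where $b\ge\log m$. Put

$$Z=\begin{pmatrix}X\\Y^T\end{pmatrix},\qquad t=2^{-4b-3},\qquad G=tZ,\qquad
H=\frac12\begin{pmatrix}-I_{2m}&G\\G^T&I_m\end{pmatrix}.$$

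Then $\|Z\|\le2^{2b+1}$, $\|G\|\le1$, and

$$(2H)^2=(I+GG^T)\oplus(I+G^TG).$$

So every eigenvalue of $H$ has modulus in $[1/2,1]$. The diagonal blocks of $H$ show that exactly $2m$ eigenvalues are negative. With $S=I$ and $k=2m$, we therefore have $\gamma\ge1$.

The projector is $\Pi_k=\frac12\big(I-H(H^2)^{-1/2}\big)$. Its leading block of order $2m$ is

$$\Pi_{11}=\tfrac12\big(I+(I+GG^T)^{-1/2}\big)=I-\tfrac14GG^T+E,\qquad\|E\|\le\tfrac3{16}\|G\|^4.$$

Here we used $0\le(1+x)^{-1/2}-1+x/2\le\frac38x^2$ for $x\ge0$.

Compute $\tilde\Pi$ with $\epsilon=t^2/16$. Then

$$\big\|4t^{-2}(I-\tilde\Pi_{11})-ZZ^T\big\|\le\tfrac14+\tfrac34t^2\|Z\|^4\le\tfrac14+\tfrac3{16}<\tfrac12.$$

Rounding to integers recovers $ZZ^T$, whose upper right block is $XY$. The projector instance has order $3m$ and parameter $O(b)$, and the remaining work takes $O(m^2b)$ bit operations. By regularity, the total is $O(F(m,b))$. ∎

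## 9. Cholesky factorization and PCA

The Cholesky algorithm of [SML, Theorem 1.2] uses $O(\log n\log\kappa+\log(1/\epsilon))$ bits, and the PCA bounds of [SML] depend on a spectral gap. Theorem 2 removes the dependence on both the condition number and the gap.

**Corollary 10.** Let $b=\lceil\log(16n/\epsilon)\rceil$. Each of the following can be computed deterministically within the bounds of Theorem 2.

1. For $M\succeq0$ of order $n$ with $\|M\|\le1$: an upper triangular $R$ with $\|R^*R-M\|\le\epsilon$.
2. For $X\in\mathbb C^{n\times n}$ with singular values $1\ge s_1\ge\dots\ge s_n$, and $k<n$: a matrix $\tilde U_k$, within $\epsilon$ of one with $k$ orthonormal columns, such that $\|X-X\tilde U_k\tilde U_k^*\|\le s_{k+1}+\epsilon$.

*Proof.* For the first claim, take a $\delta$-diagonalization $(\tilde U,\Lambda)$ of $M$. The entries of $\Lambda$ are at least $-\delta$. Let $\Lambda_+$ be its positive part, and apply Lemma 4 to $\Lambda_+^{1/2}\tilde U^*$ with accuracy $\delta$. The triangular factor satisfies $\|R^*R-M\|=O(\delta)$.

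For the second claim, take a $\delta$-diagonalization of $X^*X$, and keep the columns belonging to the $k$ largest entries of $\Lambda$. Weyl's inequality gives $\|X(I-U_kU_k^*)\|^2\le s_{k+1}^2+2\delta$. Hence $\|X-X\tilde U_k\tilde U_k^*\|\le s_{k+1}+O(\sqrt\delta)$.

In both cases, take $\delta$ to be a small constant times $\epsilon^2$. ∎
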